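\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\bC}{\mathbb C}\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}\newcommand{\bF}{\mathbb F}\newcommand{\Qb}{\overline{\bQ}}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fn}{\mathfrak n}
\newcommand{\fsp}{\mathfrak{sp}}\newcommand{\fso}{\mathfrak{so}}\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
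\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{setup}[lemma]{Set-up}

\title[Unlikely intersections in products of Siegel varieties]
{Unlikely intersections with special subvarieties of a product of Siegel modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Zilber--Pink conjecture for curves in a product of moduli spaces of principally polarised abelian varieties, except at points whose Mumford--Tate groups are built from four explicit families. The curve is subject to no hypothesis of asymmetry, degeneration or field of definition. This gives Orr's conjecture on Hecke translates for all special subvarieties outside those families, including every one of less than half the ambient dimension and many much larger ones. Generic points of Hecke correspondences are among the cases left open.

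The main step is a height bound which is polynomial in the degree. It is proved using auxiliary polynomials on level covers of the curve and the action of Frobenius on Tate modules. Finiteness follows by the Pila--Zannier method.
\end{abstract}

\maketitle

\section{Introduction}

A curve in a Shimura variety is \textbf{Hodge generic} if no proper special subvariety contains it. The Zilber--Pink conjecture \cite{Pin05} predicts that such a curve has only finitely many points on special subvarieties of codimension at least~$2$. Orr singled out the following part of this prediction.

\begin{conjecture}[{\cite[Conjecture~1.2]{Orr21}}]\label{conj}
Let $S$ be a Shimura variety, $Z\subset S$ a special subvariety of codimension at least $2$ and $V\subset S$ an irreducible Hodge generic curve. Then only finitely many points of $V$ lie on Hecke translates of $Z$.
\end{conjecture}

He deduced this from two arithmetic conjectures, and obtained unconditional results for the diagonal of $\cA_g\times\cA_g$ under restrictions on both the curve and the points. In this paper
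\[ S=\cA_{g_1}\times\dots\times\cA_{g_n}, \]
where $\cA_g$ is the moduli space of principally polarised abelian varieties of dimension $g\ge1$. We prove Conjecture~\ref{conj} for every curve $V$ and every $Z$ outside an explicit list, and we treat all these $Z$ simultaneously.

\subsection{Unconditional results}

For $s=(s_1,\dots,s_n)\in S$, let $\fh_s$ be the Lie algebra of the Hodge group of $A_s=\prod A_{s_i}$. It acts on the symplectic spaces $H_i=H_1(A_{s_i},\bQ)$. We call $s$ \textbf{standard} if $\{1,\dots,n\}$ can be partitioned into blocks so that $\fh_s\otimes\bC$ is a direct sum of one algebra for each block, taken from the following list. The decompositions are orthogonal and are taken over $\bC$.
\begin{enumerate}[(1),start=0]
\item A block $\{i\}$, with algebra $\fsp(H_i)$.
\item A block $\{i\}$, with $H_i=W_1\oplus W_2$ and algebra $\fsp(W_1)\oplus\fsp(W_2)$.
\item A block $\{i\}$, with $H_i=W_1\oplus W_2\oplus W_3$, $\dim W_1=\dim W_2=2$ and algebra $\bigoplus\fsp(W_j)$.
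\item A block $\{i,j\}$, with $H_i\cong H_j$ and algebra $\fsp(H_i)$ acting diagonally.
\item A block $\{i,j\}$, with $H_i=W\oplus W'$, $H_j=W\oplus W''$, $\dim W=2$ and algebra $\fsp(W)\oplus\fsp(W')\oplus\fsp(W'')$. The first summand acts diagonally, and $W'$ or $W''$ may be zero.
\end{enumerate}
Type (0) imposes no condition. Type (1) arises from two isogeny factors or from real multiplication by a quadratic field, and type (2) arises for example from two elliptic factors. Type (3) describes the Hodge generic points of a Hecke correspondence, and type (4) a shared elliptic factor.

\begin{theorem}\label{main}
Let $V\subset S$ be an irreducible Hodge generic curve over $\bC$. Among the points of $V$ which lie on special subvarieties of codimension at least $2$, all but finitely many are standard.
\end{theorem}

\begin{corollary}\label{cor-translates}
Let $V$ be as in Theorem~\ref{main}. Consider the special subvarieties $Z\subset S$ of codimension at least $2$ whose Hodge generic points are not standard. Their union meets $V$ in a finite set, and Conjecture~\ref{conj} holds for each of them. If $\dim S\ge2$, they include every special subvariety with $\dim Z<\frac12\dim S$.
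\end{corollary}

These subvarieties need not be of PEL type, and they need not be small. For $g\ge5$, the locus in $\cA_g$ where two abelian surfaces split off up to isogeny is covered, although its codimension is only $4g-12$. For isogeny relations we obtain the following.

\begin{corollary}\label{cor-isogenies}
Let $V$ be as in Theorem~\ref{main}.
\begin{enumerate}[(i)]
\item Let $n=2$, and consider the points of $V$ at which $A_{s_1}$ and $A_{s_2}$ have a common isogeny factor of dimension at least $2$. If $g_1\ne g_2$, there are finitely many. If $g_1=g_2$, all but finitely many are Hodge generic points of Hecke correspondences.
\item If $n=3$, there are finitely many points of $V$ at which $A_{s_1}$, $A_{s_2}$ and $A_{s_3}$ have a common non-zero isogeny factor.
\item If $V\subset\cA_g\times\cA_g$, $g\ge2$, is defined over $\Qb$ and asymmetric in the sense of \cite{Orr21}, then $A_{s_1}$ and $A_{s_2}$ are isogenous for only finitely many $s\in V$.
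\end{enumerate}
\end{corollary}

Part (iii) is \cite[Theorem~1.3]{Orr21} without the restriction $\End A_{s_1}\cong\bZ$. We do not prove finiteness of the standard points. In particular we cannot remove asymmetry from (iii); the obstacle is described at the end of section~\ref{sec:height}.

\subsection{Previous results}

The asymmetry hypothesis goes back to Habegger and Pila \cite{HP12}. Daw and Orr \cite{DO} instead used G-functions and a hypothesis of multiplicative degeneration. Without either hypothesis, the Zilber--Pink conjecture was recently proved for curves over $\Qb$ in $\cA_2$ by OpenAI \cite{OAI}, and for curves in $\cA_1^3$ by Papas \cite{Pap26}. These threefolds have no standard points on special subvarieties of codimension at least $2$, so Theorem~\ref{main} contains both results. Our passage from $\Qb$ to $\bC$ follows Aslanyan, Dill, Eterovi\'c and Fowler \cite{ADEF}. Their bibliography lists an OpenAI preprint of 11 December 2026 entitled \emph{Effective Zilber--Pink for mixed Shimura varieties}. We have not seen it, and cannot compare it with our results.

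Several ideas in the proof are borrowed. As in \cite{DOP,OAI,Pap26}, one of the points being counted serves as a centre. From \cite{OAI} we take the comparison of a point with its Frobenius conjugates, the reduction to a finite list of correspondences, and the use of an auxiliary level to exclude a sign. In place of G-functions we use Weil's decomposition theorem on covers of growing level, in the quantitative style of \cite{Bom83,Abo08}. Invariant theory was combined with Faltings's theorems in a related way by Richard and Yafaev \cite{RY}.

\subsection{Outline of paper}

Section~\ref{sec:defs} fixes notation. Section~\ref{sec:conditional} shows that a height bound implies finiteness. Section~\ref{sec:stabilisers} contains the linear algebra which produces the list of standard points. The height bound is proved in section~\ref{sec:rigid} for points with a CM or constant factor, and in sections \ref{sec:covers} and~\ref{sec:height} for the other non-standard points. Section~\ref{sec:end} deduces the results stated above.

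\section{Definitions and notation}\label{sec:defs}

\subsection{Hodge algebras and their normalisers}

We use integral symplectic bases to identify $H_i$ with $\bQ^{2g_i}$. Put $H=\bigoplus H_i$, $G_i=\Sp(H_i)$ and $G=\prod G_i$. We give $\fg=\bigoplus\fg_i$ the trace form of $H$. The \textbf{codimension} of $s$ is that of the smallest special subvariety containing it, namely $\dim(\fg/\fh_s)^{-1,1}$. Since $H$ has odd weight, $\fh_s$ annihilates no non-zero vector.

Let $\fn_s$ be the normaliser of $\fh_s$ in $\fg$, and let $\pi_s\in\End(\fg)$ be the orthogonal projector onto it. The group $G$ acts on $\End(\fg)$ by conjugation. The algebra $\fn=\fn_s$ is the sum of $\fh_s$ and its centraliser. Hence it is reductive, it is its own normaliser, and its centraliser is its centre. The centre is therefore a Cartan subalgebra of the centraliser of $[\fn,\fn]$, so the algebras $\fn_s$ lie in finitely many $G(\bC)$-conjugacy classes.

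Because the centraliser is central, $H_i\otimes\Qb$ is a multiplicity-free $\fn$-module without orthogonal constituents. It is thus canonically an orthogonal sum of \textbf{pieces} $W$ of two kinds. A \textbf{symplectic} piece is irreducible. A \textbf{unitary} piece is $U\oplus U^*$, with $U$ irreducible and not self-dual. For a unitary piece, let $J_W$ act as $1$ on $U$ and $-1$ on $U^*$. These elements form a basis of the centre of $\fn\otimes\Qb$. If there is a unitary piece of dimension $2$, then $[\fh_s,\fh_s]$ has invariants in $H$, so $A_s$ has a CM isogeny factor.

Write $\fn_W$ for the image of $\fn$ in $\fsp(W)$, and $\fn_W^\perp$ for its orthogonal complement there.

\begin{lemma}\label{small}
Let $W$ be a symplectic piece of dimension $2k$ with $\fn_W\ne\fsp(W)$. Then $k\ge3$. Either $2(\dim\fn_W-1)<k^2$, or $k\in\{3,4\}$ and $\fn_W=\fsl_2\oplus\fso_k$ acts by the tensor product of the standard representations.
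\end{lemma}

\begin{proof}
If $\fn_W$ is not simple, then it lies in $\fsp_{2u}\oplus\fso_m$ with $k=um$ and $m\ge3$. The assertion follows from $\dim\fn_W\le u(2u+1)+m(m-1)/2$. If $\fn_W$ is simple, then it is the image of the ideal $\fh_s$, so $W$ is minuscule \cite[Corollary~5.11]{Pin98}. The minuscule symplectic representations other than the standard ones are $\bigwedge^r$ of $\fsl_{2r}$ for odd $r\ge3$, certain spin and half-spin representations of $\fso_m$ with $m\ge11$, and the $56$-dimensional representation of $E_7$. All satisfy the inequality.
\end{proof}

\begin{lemma}\label{codim}
If $s$ has codimension at least $2$, then $\dim(\fg/\fn_s)^{-1,1}\ge2$.
\end{lemma}

\begin{proof}
Each piece $W$, of dimension $2k$ say, contributes $\dim(\fn_W^\perp)^{-1,1}$. For a unitary piece this is at least $k(k+1)/2-k^2/4$. For a piece as in Lemma~\ref{small} it is at least $k(k+1)/2-(k^2+1)/4\ge2$. So if the conclusion fails, then $\fn_W=\fsp(W)$ for all pieces, except possibly for one unitary piece of dimension $2$. An ideal of such an algebra which acts non-trivially on every piece is the whole algebra. Thus $\fh_s=\fn_s$, a contradiction.
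\end{proof}

\subsection{The family}

Until section~\ref{sec:end}, $V$ is defined over $\Qb\subset\bC$. Choose a smooth irreducible curve $C$ with a dominant map to $V$, carrying the corresponding principally polarised abelian schemes $A_1,\dots,A_n$ with level $12$ structure. Put $A=\prod A_i$, and let $K$ be a number field over which all this is defined. We may remove finitely many points from $C$. By \cite[Theorem~1]{And92}, the monodromy group $\Gamma$ is Zariski dense in the product of those $G_i$ for which $A_i$ is not constant.

Cover $C(\bC)$ by finitely many semialgebraic \textbf{charts}, which are discs or sectors at the punctures, and trivialise the homology on each. This defines $\pi_s$ as a matrix once a chart containing $s$ is chosen. The period maps on the charts are definable in $\bR_{\mathrm{an,exp}}$. Near a puncture with parameter $t$, the Hodge norm differs from a fixed norm by a factor at most a power of $\log(1/|t|)$.

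For $s\in C(\Qb)$, let $d=\max(2,[K(s):\bQ])$, and let $h\ge2$ be an absolute logarithmic Weil height of $s$ for an ample divisor. The letter $c$ denotes positive constants, which may change from one occurrence to the next. They depend only on fixed data, and never on $s$ or on an auxiliary level. The stable Faltings height satisfies $h_F(A_s)\le ch$ \cite{Fal83}.

\subsection{Results on abelian varieties}

Let $B$ be an abelian variety of bounded dimension over a number field $k$, and put $T=\max(2,[k:\bQ],h_F(B))$. We use three theorems.
\begin{enumerate}[(A)]
\item For $\sigma\in\Gal(\Qb/\bQ)$, the isomorphism $\sigma\colon V_\ell B\to V_\ell(\sigma B)$ maps Hodge tensors of weight $0$ to Hodge tensors, independently of $\ell$. The group $\Gal(\Qb/k)$ acts on each space of such tensors through a finite quotient \cite[2.9, 2.11]{Del82}.
\item If $B'/k$ is isogenous to $B$, there is an isogeny $B\to B'$ of degree at most $cT^c$. This is the Masser--W\"ustholz theorem, in the form \cite[Th\'eor\`eme~1.4]{GR14}.
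\item If $B$ is principally polarised, $\End B_{\Qb}$ has a basis whose Rosati norms are at most $cT^c$ \cite{MW94}.
\end{enumerate}

\section{Zilber--Pink conditional on a height bound}\label{sec:conditional}

In this section we prove the following theorem. It requires a bound for the complexity of arbitrary Hodge tensors, which we derive from (A), (B) and (C).

\begin{theorem}\label{conditional}
Let $\Sigma\subset C(\Qb)$ be a set of points of codimension at least $2$, all satisfying $h\le cd^c$. Then $\Sigma$ is finite.
\end{theorem}

\subsection{Complexity of the Hodge algebra}

For a reductive group $M\subset\GL_m$, let $\varpi_M$ be the projector of $\mathfrak{gl}_m$ onto its Lie algebra, orthogonal for the trace form. For a tuple $u=(u_1,\dots,u_r)$ of matrices put $\Delta(u)=\det(\tr(u_au_b))$.

\begin{lemma}\label{vinberg}
Let $M\subset\GL_m$ be a reductive group over $\Qb$ whose linear span has dimension $r$. There is an integer $e\ge1$ such that, for every prime $\ell$, every conjugate $M'$ of $M$ over $\Qb_\ell$ and every $u\in(M'\cap\GL_m(\bZ_\ell))^r$, the matrix $e\Delta(u)^2\varpi_{M'}$ is $\ell$-integral.
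\end{lemma}

\begin{proof}
If $u\in M^r$ and $\Delta(u)\ne0$, then $u$ is a basis of the span of $M$. By Cramer's rule,
\[ \Delta(u)^2\varpi_M(X)=\sum_{a,b}c_{ab}(u)\tr(u_aX)\,u_b \]
for unique regular functions $c_{ab}$ on $M^r$. They are invariant under conjugation by $M$. Vinberg \cite{Vin96} proved that $\Qb[M^r]^M$ is integral over the image of $\Qb[\GL_m^r]^{\GL_m}$. Fix an integral equation for each $c_{ab}$. Its coefficients take values with bounded denominators on all conjugates of $\GL_m(\bZ_\ell)^r$, uniformly in $\ell$. Conjugating the displayed identity proves the lemma.
\end{proof}

\begin{proposition}\label{complexity}
For $s\in C(\Qb)$, the numerators and denominators of the entries of $\pi_s$ are at most $c(dh)^c$. The algebra $\End(A_s)\otimes\bQ$ has a basis of integer matrices satisfying the same bound.
\end{proposition}

\begin{proof}
Call an integer small if it satisfies such a bound. By Liouville's inequality, $s$ is at distance at least $\exp(-cdh)$ from the punctures. Hence the Hodge norm at $s$ and the standard norm differ by a small factor, and (C) gives the second assertion.

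Let $M\subset\GL(H)=\GL_m$ be the Mumford--Tate group. Its span is the commutant of $\End A_s$, so it has a basis $b_1,\dots,b_r$ of matrices with small integer entries. Over $\Qb$ there are finitely many possibilities for $M$ up to conjugacy, since its maximal torus is generated by cocharacters with weights $0$ and $1$. So $M$ is the stabiliser of Hodge tensors of bounded degree. By (A) and Minkowski's bound for finite rational matrix groups, there is an extension $L'/K(s)$ of bounded degree whose Galois group acts through $M(\bQ_\ell)$ for all $\ell$.

Let $\hat T$ be the full Tate module of $A_s$, and let $R=\prod R_\ell\subset\End\hat T$ be the closed span of this Galois group. For $t\ge1$, the lattice $T'=R+t\End\hat T$ in $\End\hat T\cong\hat T^m$ is Galois stable. It is therefore the Tate module of an abelian variety over $L'$ isogenous to $A_s^m$. By (B), there are a quasi-isogeny $\phi$ of $A_s^m$ and a small integer $\kappa\ge1$ with $\kappa T'\subset\phi\hat T^m\subset T'$. The $b_j$ preserve $\phi\hat T^m$ and $1\in T'$, so $\kappa b_j\in T'$. One value of $\kappa$ occurs for infinitely many factorials $t$, and for this value $\kappa b_j\in R$.

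Each $R_\ell$ has a $\bZ_\ell$-basis $u$ consisting of Galois elements, and $\Delta(u)$ divides the small non-zero integer $\kappa^{2r}\Delta(b)$. By Lemma~\ref{vinberg}, $\varpi_M$ has small denominator. It is also an orthogonal projector for the Hodge norm, so its numerators are small. Finally $\fh_s$, $\fn_s$ and $\pi_s$ are obtained from $\varpi_M$ by linear algebra in bounded dimension.
\end{proof}

\subsection{Point counting}

Let $X$ be the product of Siegel spaces which uniformises $S$. We use two results.
\begin{enumerate}[(A),start=4]
\item Let $Y\subset\bR^a\times\bR^b$ be definable and let $\epsilon>0$. Suppose that, for some sufficiently large $T$, the points of $Y$ whose first coordinate is rational of height at most $T$ have at least $T^\epsilon$ distinct second coordinates. Then $Y$ contains a continuous path whose first coordinate is semialgebraic and whose second is non-constant \cite[Corollary~7.2]{HP16}.
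\item Let $X_*\subset X$ be a pre-special subset of codimension at least $2$ whose image meets the Hodge generic curve $V$. If $\mathcal B\subset G(\bR)$ is connected and semialgebraic of dimension at most $1$, then $\mathcal B X_*$ meets the preimage of $V$ in a countable set \cite[Proposition~3.5(ii)]{Orr21}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{conditional}]
We may assume that $\Sigma$ is stable under $\Gal(\Qb/K)$. Suppose that it is infinite. Then $d$ is unbounded on $\Sigma$ by Northcott's theorem.

Let $x_s\in X$ be the period point of $s$. The algebras $\fn_s\otimes\bR$ lie in finitely many $G(\bR)$-orbits, and $x_s$ is determined by an element of $\fn_s\otimes\bR$ with square $-1$. So the pairs $(\pi_s,x_s)$ lie in finitely many $G(\bR)$-orbits. There are therefore one orbit and one chart which account for a fixed positive proportion of the conjugates of $s$, for points $s\in\Sigma$ of unbounded degree.

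Let $(\pi_*,x_*)$ be a pair in this orbit which comes from a point of $\Sigma$, and let $N\subset G$ be the stabiliser of $\pi_*$. Then $X_*=N(\bR)^+x_*$ is pre-special, and it has codimension at least $2$ by Lemma~\ref{codim}. Let $Y$ be the set of pairs in the orbit whose second coordinate lies in the period image of the chart. By Proposition~\ref{complexity}, the conjugates of $s$ give at least $d/c$ points of $Y$ with distinct second coordinates, and with rational first coordinates of height at most $cd^c$.

Now (D) gives a path $(\pi(t),x(t))$ in $Y$. Choose $\gamma(t)\in G(\bR)$ semialgebraically with $\gamma(t)\pi_*=\pi(t)$. Then $x(t)\in\gamma(t)N(\bR)x_*$. Since $N(\bR)$ has finitely many components and $x(t)$ takes uncountably many values, this contradicts (E).
\end{proof}

\section{Stabilisers in general position}\label{sec:stabilisers}

Fix a non-standard point $s_0$ such that $A_{s_0}$ has no CM isogeny factor, and put $\fn=\fn_{s_0}$. We show that an element resembling a Frobenius of degree one cannot fix a general vector of $\fn^\perp\subset\fg$, except in one case. That case is then excluded by a calculation over finite fields.

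\subsection{Characteristic zero}

Let $E$ be a number field over which the pieces are defined. We work over $\Qb_\ell$, with a fixed embedding of $\Qb$. Let $\mathcal N$ be the group of automorphisms of $H$ which permute the $H_i$ by symplectic similitudes and normalise $\fn$. It permutes the pieces. Call $F\in\mathcal N(\Qb_\ell)$ \textbf{Frobenius-like} if, on each piece which it preserves, its characteristic polynomial has coefficients in $E$ and its multiplier is a non-square in $E$. Such an $F$ is not scalar on any piece.

\begin{proposition}\label{stabiliser}
There is a non-zero polynomial $P$ on $\fn^\perp$, with rational coefficients and independent of $\ell$, with the following property. Suppose that a Frobenius-like element $F$ fixes some $a\in\fn^\perp\otimes\Qb_\ell$ with $P(a)\ne0$. Then some $H_i$ is a unitary piece. Moreover $F$ preserves every such $H_i$ and has trace zero on it.
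\end{proposition}

\begin{proof}
We impose finitely many non-empty Zariski open conditions on $a$, defined over $\Qb$. Taking a norm then gives $P$. We may replace $F$ by its semisimple part.

Join two pieces by an \textbf{edge} if they lie in the same $H_i$. Write $a_{WW'}\colon W'\to W$ for the blocks of $a$, and $a_W$ for the projection of $a_{WW}$ to $\fn_W^\perp$. The $a_W$, together with one block for each edge, vary freely; the opposite block is minus the adjoint. We require the non-zero quadratic forms among $\tr(a_W^2)$ and $\tr(a_{WW'}a_{W'W})$ to take distinct values. Then $F$ preserves every edge, and every piece with $\fn_W\ne\fsp(W)$.

If $F$ preserves $W$, then operators commuting with $F$ cannot generate $\End W$. We shall play this against two facts.
\begin{enumerate}[(a)]
\item Two general elements of $\fsp(W)$ generate $\End W$.
\item If $\dim W\ge4$ and $b\in\fsp(W)$ has distinct eigenvalues, then $b$ and $z=a_{WW'}a_{W'W}$ generate $\End W$ for general $a_{WW'}$.
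\end{enumerate}
For (b), take a symplectic eigenbasis $e_{\pm j}$ of $b$. The $(j,k)$ entry of $z$ is, up to sign, the pairing of $a_{W'W}e_{-j}$ with $a_{W'W}e_k$. In general this is non-zero whenever $k\ne-j$, and the corresponding matrix units generate $\End W$. The proof of (a) is similar.

\emph{Unitary pieces.} Let $W$ be unitary, so that $\dim W\ge4$. We have $FJ_W=\varepsilon J_WF$ with $\varepsilon=\pm1$. Hence $F$ commutes with the component $b$ of $a_W$ which anticommutes with $J_W$. The space of possible $b$ contains a Cartan subalgebra of $\fsp(W)$, so we may require $b$ to have distinct eigenvalues. By (b), $W$ has no edge, and so $W=H_i$. Now $Fe_j=\lambda_je_j$, and $J_W$ exchanges the lines of $e_j$ and $e_{-j}$. Thus $\lambda_{-j}=\varepsilon\lambda_j$. If $\varepsilon=-1$, the trace is zero. If $\varepsilon=1$, each $\lambda_j$ is a square root of the multiplier, and the trace is zero because it lies in $E$.

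It remains to obtain a contradiction when all pieces are symplectic.

\emph{Proper irreducible subalgebras.} Suppose that $\fn_W\ne\fsp(W)$ and $\dim W=2k$. Let $\nu$ be the multiplier of $F$ on $W$, and let $\rho$ be the rank of $\Ad F-1$ on $\fsp(W)$. The eigenvalues $\pm\sqrt\nu$ have the same multiplicity $j$. So the centraliser of $F$ in $\fsp(W)$ has dimension at most $j(j+1)+(k-j)^2$. It follows that $\rho\ge k^2$, with equality only if $F^2=\nu$ on $W$.

By Rosenlicht's theorem, the differentials of the rational invariants span the conormal space to a general orbit. Hence, for general $a_W$, its stabiliser in the normaliser of $\fn_W$ acts trivially on $\fn_W^\perp/[\fn_W,a_W]$. This gives
\[ \rho\le2(\dim\fn_W-\dim\fn_W^F). \]
Here $\dim\fn_W^F$ is at least the number of orbits of $F$ on the simple ideals. By Lemma~\ref{small}, $\fn_W=\fsl_2\oplus\fso_k$ with $k\in\{3,4\}$, and there is just one orbit. For $k=3$ this is impossible, because the two ideals act differently on $W$. For $k=4$ the three ideals are permuted cyclically, so $F^2\ne\nu$ and $16<\rho\le16$. We conclude that $\fn_W=\fsp(W)$ for every piece.

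\emph{The graph of pieces.} Join two pieces by a \textbf{link} if they are isomorphic $\fn$-modules. Linked pieces lie in different $H_i$. Now $\fn$ is the sum of one $\fsp(W)$ for each isomorphism class, and $\fh_{s_0}=\fn$. A link identifies $\fsp(W)$ with $\fsp(W')$ and provides an element $b_{WW'}=a_{WW}-a_{W'W'}$. For fixed $W$ these vary freely, and independently of the edges and of the other isomorphism classes. We require the numbers $\tr(b_{WW'}^2)$ to be distinct, so that $F$ preserves every link.

A component of the graph with at most two vertices has type (0), (1) or (3). Consider a larger component. Then $F$ preserves all its pieces, and commutes with all its $a_{WW'}$ and $b_{WW'}$. By (a), each piece has at most one link. So one end of each link has an edge, and by (b) all linked pieces are planes. We need two further restrictions, in which we abbreviate $a_{W_iW_j}$ to $a_{ij}$.

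First, if $W_1,W_2,W_3$ lie in one $H_i$, in order of increasing dimension, then $\dim W_2=2$. For otherwise the products around closed paths generate $\End W_1$ for some $a$, hence for general $a$. If $\dim W_1\ge4$, then $a_{13}a_{32}a_{21}$ can be any endomorphism, and the reverse path gives minus its adjoint. We take it to be $b+z$ as in (b). If $\dim W_1=2$, let $a_{32}$ map two orthogonal symplectic planes of $W_2$ to two such planes of $W_3$, with different non-zero determinants, and vanish on their orthogonal complement. The projectors $e,e'$ onto the first two planes are polynomials in $a_{23}a_{32}$. The elements $a_{13}a_{32}ea_{21}$ and $a_{13}a_{32}e'a_{21}$ can then be prescribed independently.

Second, let $W_1,W_2$ be planes in one $H_i$, and identify them by $a_{12}$, which is invertible in general. Each link at $W_1$ or $W_2$ gives a general element of $\fsl(W_1)$ commuting with $F$. So does each further piece $W_3$ of $H_i$, through the traceless part of $a_{13}a_{32}a_{21}$. These elements are independent, so by (a) there is at most one of them.

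Suppose that some $H_i$ in the component has at least three pieces. By the two restrictions it has exactly three, two of which are unlinked planes. If the third were linked it would be a plane, contrary to the second restriction. So the component has type (2). Otherwise each $H_i$ has at most two pieces, of which at most one is linked, and the component has type (4). Thus $s_0$ is standard, a contradiction.
\end{proof}

\subsection{Finite fields}

\begin{lemma}\label{finitefield}
Let $g\ge2$, $\ell>2g+1$ and $\varepsilon=\pm1$. Let $J,J'\in\fsp_{2g}(\bF_\ell)$ have non-zero scalar squares $D,D'$. There is $\gamma\in\Sp_{2g}(\bF_\ell)$ such that no $F\in\GSp_{2g}(\bF_\ell)$ of trace zero satisfies $FJF^{-1}=\varepsilon J$ and commutes up to sign with $\gamma J'\gamma^{-1}$.
\end{lemma}

\begin{proof}
By Lang's theorem, the elements with a given non-zero scalar square form one conjugacy class. It therefore suffices to construct one pair $J,J'$ for which $\gamma=1$ works.

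If $\varepsilon=1$, put $\chi=(T-t)^g$, where $t\ne0$ and $t^2\ne4DD'$. If $\varepsilon=-1$, put $\chi=(T-t)(T-t')^{g-1}$, where $t^2-4DD'$ is a non-zero square and $t'^2-4DD'$ is a non-square. Let $R=\bF_\ell[T]/(\chi)$. The relations $J^2=D$, $J'^2=D'$ and $JJ'+J'J=T$ define a quaternion algebra over the finite ring $R$, hence a copy of $\mathrm M_2(R)$. Give $R^2$ the symplectic form $\lambda\circ\det$, where $\lambda$ generates the $R$-module $\Hom(R,\bF_\ell)$. Then $J,J'\in\fsp(R^2)$.

Suppose that $F$ exists. The roots of $\chi$ are not symmetric under negation, so $F$ cannot anticommute with $T$. Hence $F$ is $R$-linear and $FJ'F^{-1}=\varepsilon J'$, and the multiplier of $F$ is $\det_RF\in\bF_\ell^\times$. If $\varepsilon=1$, then $F\in R$ and $F^2\in\bF_\ell^\times$. As $R$ is local, $F$ is a scalar, and its trace is non-zero. If $\varepsilon=-1$, then $F=e[J,J']$ with $e\in R$, so $-e^2(T^2-4DD')\in\bF_\ell^\times$. Evaluating at $t$ and $t'$ gives a contradiction.
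\end{proof}

\section{Height bounds: CM and constant factors}\label{sec:rigid}

Call $s$ \textbf{rigid} if, for some non-constant $A_i$, the fibre $A_{i,s}$ has a non-zero isogeny factor which either has CM or is one of the constant $A_j$. We treat these points using the positivity of the Hodge bundle.

\begin{proposition}\label{rigid}
Every rigid point $s\in C(\Qb)$ satisfies $h\le cd$.
\end{proposition}

\begin{proof}
Let $B\subset A_{i,s}$ be the isotypic component of a simple factor of this kind. Let $b$ be its dimension and $\chi$ the degree of its induced polarisation. By Proposition~\ref{complexity}, the centre of $\End(A_s)\otimes\bQ$ is generated by an integer matrix with entries at most $c(dh)^c$. So $\chi$ and the discriminants of the fields in this centre satisfy a bound of the same form.

The variety $B$ is isogenous to a power $B_0$ of either some constant $A_j$, or a simple abelian variety with CM by a maximal order. In the second case $h_F(B_0)$ is at most a constant times any fixed positive power of the discriminant \cite[section~3]{Tsi18}. In both cases $B_0$ is defined over a field of degree at most $c(dh)^c$. An isogeny changes $h_F$ by at most half the logarithm of its degree, so (B) gives
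\begin{equation}\label{upper}
h_F(B)+\tfrac12\log\chi\le c(dh)^{1/2}.
\end{equation}

After a fixed finite cover, $A_i$ extends to a semiabelian scheme over a projective integral model of the completion of $C$, by Gabber's lemma \cite[section~1]{Del85}. Let $\cE$ be its Hodge bundle. On the generic fibre, $\cE$ is the sum of an ample bundle and a unitary flat bundle which comes from a local subsystem of $H^1$ \cite[4.10]{Kol87}. The second summand is zero because the monodromy is irreducible. Fix an ample hermitian line bundle $\mathcal L$. For some $m$, finitely many integral sections generate $\mathrm{Sym}^m(\bigwedge^b\cE)\otimes\mathcal L^{-1}$ on the generic fibre.

Restricting differentials to $B$, one of these sections gives a non-zero integral map $\mathcal L_s\to(\det\omega_B)^{\otimes m}$. Give $\cE$ and $\omega_B$ the metrics defined by the polarisation. The norms of the sections grow at most like powers of $\log(1/|t|)$ at the punctures. By concavity of the logarithm, the archimedean places contribute at most $c\log h$ to the height of this map. The normalised degree of $\det\omega_B$ for this metric is $h_F(B)+\frac12\log\chi$, up to an additive constant. With \eqref{upper} we obtain $h\le c(dh)^{1/2}+c\log h$, as required.
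\end{proof}

\section{Heights on level covers}\label{sec:covers}

The height of $s$ is accounted for by the places at which $s$ is close to a fixed centre $s_0$. We show that the resulting identifications of torsion points are evenly distributed. We then show that few of these places are fixed by a given automorphism of $\Qb$, unless that automorphism is of a special kind.

\begin{setup}\label{setup}
No $A_i$ is constant, and $\dim S\ge2$. A point $s_0\in C(K)$ is fixed, and $\fn_0=\fn_{s_0}$ contains no $\fg_i$. After shrinking $C$ and enlarging $K$, there is a finite \'etale $K$-morphism $x\colon C\to U\subset\mathbb A^1$ with $x(s_0)=0$. The variable point $s\in C(\Qb)$ satisfies $\xi=x(s)\ne0$, and $\fn_s$ is $G(\bC)$-conjugate to $\fn_0$.
\end{setup}

Put $\pi_0=\pi_{s_0}$, $L=K(s)$ and $\Lambda=d\log h$, and take $h=\max(2,h(\xi))$. An integral over the places $v$ of $\Qb$ means the usual normalised sum over the places of a sufficiently large number field. The \textbf{mass} of a set $\Omega$ of places is
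\[ \mu(\Omega)=\int_\Omega\log^+(1/|\xi|_v). \]
The total mass is $h(\xi)$. For points $w,z$ of affine space put $\delta_v(w,z)=\log^+(1/\|w-z\|_v)$, using the maximum norm.

\subsection{Auxiliary polynomials}

The \textbf{size} of a polynomial over $\Qb$ is the maximum of its degree and its affine logarithmic height, and the size of a point is its height. All our polynomials have a bounded number of variables. Resultants, suitably normalised factors, and Cramer's rule for at most $B$ equations and unknowns therefore turn data of size at most $B$ into data of size at most $cB^c$.

\begin{lemma}\label{auxiliary}
Let $I\subset\Qb[X_1,\dots,X_r]$, $r\le4$, be generated by at most two polynomials of size at most $B\ge2$. Let $Z$ be a set of at most $B$ points of size at most $B$. Let $\cM\ni1$ be a set of monomials of degree at most $B$, and let $k\le B$ be a positive integer. Suppose that
\[ \#\cM>\sum_{z\in Z}\dim\Qb[X]/(I+\mathfrak m_z^k). \]
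Then the span of $\cM$ contains a non-zero polynomial $Q$ of size at most $cB^c$ such that every zero $w$ of $I$ with $Q(w)\ne0$ satisfies
\[ k\int\max_{z\in Z}\delta_v(w,z)\le\int\log\max_{M\in\cM}|M(w)|_v+cB^c. \]
\end{lemma}

\begin{proof}
Let $\Phi_j$ be the generators. The conditions $R_z:=Q-\sum_jQ_{z,j}\Phi_j\in\mathfrak m_z^k$, with $\deg Q_{z,j}<k$, are linear in the coefficients of $Q$ and the $Q_{z,j}$. They have a solution with $Q\ne0$. Cramer's rule gives a basis of solutions of size at most $cB^c$, and we choose a member with $Q\ne0$. Where $\|w-z\|_v<1$ for some $z$, choose the nearest $z$ and bound $Q(w)=R_z(w)$ by expanding $R_z$ about $z$. Elsewhere bound $Q(w)$ directly. The product formula gives the result.
\end{proof}

\begin{lemma}\label{runge}
Let $\Psi(x,u)$ be irreducible, of size at most $B\ge2$ and of degree $m\ge1$ in $u$. Let $z=(0,u_0)$ have size at most $B$, and let $e$ be the order of $\Psi(0,u)$ at $u_0$. Every zero $w=(\xi,\eta)$ of $\Psi$ with $\xi\ne0$ satisfies
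\[ \int\delta_v(w,z)\le(e/m+1/B)h(\xi)+cB^c. \]
\end{lemma}

\begin{proof}
The quotient by $(\Psi)+\mathfrak m_z^k$ has dimension at most $ke$. Apply Lemma~\ref{auxiliary} to the monomials $x^iu^j$ with $i\le ke/m$ and $j<m$. We have $h(\eta)\le cB^c(h(\xi)+1)$, so if $Q(w)\ne0$ the result follows on taking $k$ to be a large power of $B$. If $Q(w)=0$, the resultant of $Q$ and $\Psi$ shows that $h(\xi)\le cB^c$, and the integral is at most $h(\xi)$.
\end{proof}

\subsection{Distribution of close places}

By strong approximation \cite{MVW}, $\Gamma\to G(\bZ/q\bZ)$ is surjective for all square-free $q$ prime to a fixed integer. We consider only such $q$. The symplectic bases of the $A_i[q]$ then form an irreducible $G(\bZ/q\bZ)$-torsor $C_q\to C$. Let $m_q=\deg x\cdot\#G(\bZ/q\bZ)\le cq^c$ be its degree over $U$.

\begin{lemma}\label{equations}
There is a rational function $y$ on $C_q$, finite and injective on the fibre $x=0$, whose irreducible equation $\Phi(x,y)$ has size at most $cq^c$. There are numbers $R_v\in(0,1]$ with $\int\log(1/R_v)\le cq^c$ such that $C_q\to U$ splits completely over the disc $|x|_v<R_v$. On the sheet through a point $z$ of the fibre we have $|y-y(z)|_v\le|x|_v/R_v$.
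\end{lemma}

\begin{proof}
Fix a projective embedding of the total space of the fibre product $\prod A_i^{2g_i}$, in which $C_q$ is a curve of torsion points. By \cite[Theorem~A]{Sil83}, every $z\in C_q(\Qb)$ has height at most $c(h(x(z))+1)$, with $c$ independent of $q$. We can take for $y$ a ratio of linear forms with integer coefficients at most $m_q^2$. Then $h(y(z))\le c(h(x(z))+\log q+1)$, so $y$ has degree at most $cm_q$. The points with $x\in\{1,\dots,cq^c\}$ give more than $(\deg\Phi)^2$ zeros of $\Phi$. These determine $\Phi$ up to a scalar, and Cramer's rule bounds its size.

The polynomial $\Phi(0,y)$ has $m_q=\deg_y\Phi$ simple roots. Let $M_v\ge1$ bound all coefficients of the polynomials $\Phi(x,y(z)+t)/\frac{\partial\Phi}{\partial y}(0,y(z))$. For $|x|_v<(c_vM_v)^{-2}$, each of them has a unique analytic root $t$ with $|t|_v\le c_vM_v|x|_v$. Here $c_v=1$ at finite places, and $c_v$ is an absolute constant otherwise. To obtain $R_v$, multiply $(c_vM_v)^{-2}$ by the least distance between the $y(z)$ and by the distance from $0$ to $\mathbb A^1\setminus U$, each truncated at~$1$.
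\end{proof}

Call $v$ \textbf{$q$-close} if $|\xi|_v<1$, the finite \'etale map $A[q]\to U$ splits completely over the disc $|x|_v\le|\xi|_v$, and $s$ and $s_0$ lie on the same sheet of $C$. We say \textbf{close} for $1$-close. By Lemma~\ref{equations}, the close places which are not $q$-close have mass at most $cq^c$.

At a $q$-close place, transport along the sheets gives an isomorphism $A_s[q]\to A_{s_0}[q]$. In our fixed homology bases it is an element $\gamma_v\in G(\bZ/q\bZ)$. Let $\tilde s\in C_q$ be the chosen basis at $s$. The sheet through $\tilde s$ passes through a point $z(\gamma_v)$ above $s_0$, and $\gamma\mapsto z(\gamma)$ is a bijection onto the fibre over $s_0$. We identify $\tilde s$ and $z(\gamma)$ with their coordinates $(x,y)$. If $y$ has a pole at $\tilde s$, then $h\le cq^c$ and the estimates below are trivial, so we ignore this case. For $q$-close $v$, Lemma~\ref{equations} gives
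\begin{equation}\label{proximity}
\log(1/|\xi|_v)\le\delta_v(\tilde s,z(\gamma_v))+\log(1/R_v).
\end{equation}

\begin{proposition}\label{equidistribution}
For each $\gamma\in G(\bZ/q\bZ)$, the mass of the $q$-close places with $\gamma_v=\gamma$ lies between $h/(2m_q)-cq^c$ and $2h/m_q+cq^c$.
\end{proposition}

\begin{proof}
The places with $|\xi|_v\ge R_v$ have mass at most $cq^c$. Divide the others into $m_q$ classes according to the sheet containing $\tilde s$. By Lemmas \ref{runge} and~\ref{equations}, each class has mass at most $(1/m_q+1/(2m_q^2))h+cq^c$. Subtracting the other classes from the total gives the lower bound.
\end{proof}

Define a polynomial function on $G$ by
\[ f(\gamma)=\tr(\pi_0\circ(\gamma\pi_s)). \]
For each $i$, it is not invariant under translation by $G_i$. Indeed, choose $\gamma\in G(\bC)$ with $\gamma\pi_s=\pi_0$. For $\beta\in G_i(\bC)$ unitary for the Hodge norm at $s_0$, we have $f(\beta\gamma)=\dim\fn_0$ only if $\beta$ normalises $\fn_0$. These $\beta$ are Zariski dense in $G_i$, which does not normalise $\fn_0$. As $f$ has bounded degree, there is a $\beta_i$ in a fixed finite subset of $G_i(\bZ)$ for which $f(\beta_i\gamma)-f(\gamma)$ is not identically zero.

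Call a prime $\ell$ \textbf{good} if it is an allowed level, $\pi_0$ and $\pi_s$ are $\ell$-integral, and these $n$ polynomials are non-zero on $G$ modulo $\ell$. Each polynomial is non-zero at some point of a fixed finite subset of $G(\bZ)$. By Proposition~\ref{complexity}, at most $c\Lambda$ primes fail to be good.

A non-zero polynomial of bounded degree vanishes on a proportion at most $c/\ell$ of $G(\bF_\ell)$ or $G_i(\bF_\ell)$. So for good $\ell$ and each $i$ we have the following property.
\begin{quote}
$(*)$ On all but a proportion $c/\ell$ of the cosets of $G_i(\bF_\ell)$ in $G(\bF_\ell)$, the function $f$ takes each value on a proportion at most $c/\ell$ of the coset.
\end{quote}

By (A), the group $\Gal(\Qb/L)$ fixes $\pi_0$ and $\pi_s$. Transport is compatible with this group. Hence whether $v$ is $\ell$-close, and the value $f(\gamma_v)\in\bF_\ell$, depend only on the restriction of $v$ to $L$. Proposition~\ref{equidistribution} and $(*)$ now give:

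\begin{corollary}\label{oneplace}
If $\ell$ is good, the close places above any one place of $L$ have mass at most $ch/\ell+c\ell^c$.
\end{corollary}

\subsection{Linking curves}

For $\tau\in\Gal(\Qb/\bQ)$, write $A^\tau\to C^\tau$ for the conjugate family. There are finitely many such families. Let $D\subset C\times C^\tau$ be an irreducible closed curve dominating both factors. We call $D$ a \textbf{linking curve} if, over some finite cover of $D$, each $A_i$ is isogenous to some $A_j^\tau$. Because of the large monodromy, $i\mapsto j$ is then a permutation, and each isogeny multiplies the polarisations by a positive integer.

\begin{lemma}\label{linking}
There are finitely many linking curves.
\end{lemma}

\begin{proof}
Let $Y$ be the closure of the image of $C$ at level $12$. Let $\tilde Y\subset X$ be the analytic component of its preimage which contains the period image, and let $\Theta\subset\mathrm{Aut}(X)$ be the stabiliser of $\tilde Y$. The Lie algebra of $\Theta$ is stable under $\Gamma$, so it is an ideal of $\fg_\bR$. If it were non-zero, the curve $\tilde Y$ would be a factor of $X$ times a point. This is excluded by Set-up~\ref{setup}, so $\Theta$ is discrete. It acts properly discontinuously on the normalisation of $\tilde Y$, a hyperbolic Riemann surface on which $\Gamma$ has finite covolume. Hence $[\Theta:\Gamma]$ is finite.

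The isogenies on a linking curve give $\theta\in\mathrm{Aut}(X)$ which maps the period image of $C^\tau$ into $\tilde Y$, first locally and then by analytic continuation. Any two such $\theta$ differ by an element of $\Theta$. The coset $\Gamma\theta$ determines the closure of the image of $D$ in $Y\times C^\tau$, and this leaves finitely many possibilities for $D$.
\end{proof}

\begin{lemma}\label{monodromy}
Let $D$ be a non-linking curve as above, lying over an irreducible plane curve $Q(x,x')=0$ of degree at most $B\ge2$. There is an index $i$ such that, for all but $cB^c$ primes $\ell$, the monodromy group of $A[\ell]\times A^\tau[\ell]$ on the normalisation of $D$ contains $G_i(\bF_\ell)\times1$.
\end{lemma}

\begin{proof}
Let $D^\circ\subset D$ be the open set where $\partial Q/\partial x'\ne0$. By the Milnor--Thom bound, the products of charts of $C$ and $C^\tau$ cut $D^\circ$ into at most $cB^c$ connected open sets. The monodromy group $\Pi$ of $D^\circ$ is therefore generated by products of at most $cB^c$ transition matrices, taken from a fixed finite set.

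Choose $i$ such that $A_i$ is not isogenous to any $A_j^\tau$ over any finite cover. Let $t_i$ and $t_j'$ be the corresponding traces. Then $t_i^2-t_j'^2$ is not identically zero on $\Pi$. Otherwise, by Goursat's lemma, the two local systems would be isomorphic on a finite cover. Their homomorphisms would form a Hodge structure of rank one and weight zero, which would give an isogeny \cite[4.4]{Del71}. The function $t_i^2-t_j'^2$ is a linear form on the matrices of a representation of bounded dimension, so it is non-zero on a word of bounded length in the generators. Its value there is an integer of absolute value at most $\exp(cB^c)$. Discard the primes dividing these integers, and those below $cB$.

The group $G(\bF_\ell)$ is generated by elements of order $\ell$, so it has no proper subgroup of index less than $\ell$. Hence $\Pi$ surjects onto $G(\bF_\ell)$ on each side. It also surjects onto the product of $G_i(\bF_\ell)$ with any factor on the second side. If not, Goursat's lemma would give an isomorphism of projective symplectic groups. This would be induced by a similitude, forcing $t_i^2\equiv t_j'^2$. So for each factor other than $G_i$, the elements which are trivial in that factor surject onto the perfect group $G_i(\bF_\ell)$. Taking iterated commutators proves the lemma.
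\end{proof}

\subsection{Places fixed by an automorphism}

Define $v^\tau$ by $|\alpha|_{v^\tau}=|\tau\alpha|_v$. Let $\Omega_\tau$ be the set of close places $v$ such that $v$ and $v^\tau$ agree on $L$. It depends only on $\tau|_L$.

\begin{proposition}\label{conjugates}
If $(s,\tau s)$ lies on no linking curve and $\ell$ is good, then
\[ \mu(\Omega_\tau)\le ch\ell^{-1/2}+c(\ell\Lambda)^c. \]
\end{proposition}

\begin{proof}
Put $w=(\tilde s,\tau\tilde s)$. This is a point of the surface $\Phi(x,y)=\Phi^\tau(x',y')=0$, formed at level $\ell$. Let
\[ Z=\{(z(\gamma),\tau z(\gamma')):\gamma,\gamma'\in G(\bF_\ell),\ f(\gamma)=f(\gamma')\}. \]
If $v\in\Omega_\tau$ is $\ell$-close, then so is $v^\tau$. Moreover $|\tau\xi|_v=|\xi|_v$ and $f(\gamma_v)=f(\gamma_{v^\tau})$. Applying \eqref{proximity} at $v$ and $v^\tau$ gives
\begin{equation}\label{twovariables}
\mu(\Omega_\tau)\le\int\max_{z\in Z}\delta_v(w,z)+c\ell^c.
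\end{equation}

By $(*)$, $Z$ consists of at most $cm_\ell^2/\ell$ points, all smooth on the surface. Lemma~\ref{auxiliary} therefore applies to the monomials of degree at most $ck\ell^{-1/2}$ in each of $x,x'$ and less than $m_\ell$ in each of $y,y'$. Take $k$ to be a large power of $\ell$. If the resulting polynomial is non-zero at $w$, we obtain the proposition.

Suppose that it vanishes at $w$. It does not vanish on the whole surface, so eliminating $y$ and $y'$ gives an irreducible $Q(x,x')$ of size at most $c\ell^c$ with $Q(\xi,\tau\xi)=0$. If $Q$ involves only one variable, then $h\le c\ell^c$ and we are done. Otherwise $(s,\tau s)$ lies on a non-linking curve $D$ over $Q=0$. Choose a good prime $\ell'$ with $\ell\le\ell'\le c(\ell\Lambda)^c$ to which Lemma~\ref{monodromy} applies. From now on $w$, $Z$ and \eqref{twovariables} are taken at level $\ell'$.

Let $\tilde D$ be the normalisation of a component through $w$ of the preimage of $D$ in $C_{\ell'}\times C_{\ell'}^\tau$. Let $m$ be the degree of $x$ on $\tilde D$. Write $e(\gamma,\gamma')$ for the sum of the orders of $x$ at the points above $(z(\gamma),\tau z(\gamma'))$. The group $G_i(\bF_{\ell'})\times1$ acts on $\tilde D$, so $e(\gamma,\gamma')$ depends on $\gamma$ only through its $G_i(\bF_{\ell'})$-coset. Also $\sum_{\gamma'}e(\gamma,\gamma')\le m/m_{\ell'}$ for each $\gamma$. By $(*)$,
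\begin{equation}\label{multiplicities}
\sum_{f(\gamma)=f(\gamma')}e(\gamma,\gamma')\le cm/\ell'.
\end{equation}

Choose $u=y+k_1x'+k_2y'$ so that $x$ and $u$ generate the function field of $\tilde D$. We also require that, among the zeros of $x$ on the completion of $\tilde D$, the value $u(z)$ for $z\in Z$ is taken only at points above $z$. This excludes at most $c\ell'^c$ lines of pairs $(k_1,k_2)$, so we may take integers at most $c\ell'^c$. Elimination shows that the equation $\Psi(x,u)$ of $\tilde D$ has size at most $c\ell'^c$. The order of $\Psi(0,u)$ at $u(z)$ is the corresponding $e(\gamma,\gamma')$. Apply Lemma~\ref{runge} at each point $(0,u(z))$, with $B$ a large power of $\ell'$, and sum over $Z$. By \eqref{twovariables} and \eqref{multiplicities}, $\mu(\Omega_\tau)\le ch/\ell'+c\ell'^c$.
\end{proof}

\section{Height bounds: the remaining non-standard points}\label{sec:height}

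We now combine sections \ref{sec:stabilisers} and~\ref{sec:covers}. If $h$ is large, we find a close place whose Frobenius gives an element forbidden by section~\ref{sec:stabilisers}.

\begin{theorem}\label{height}
In Set-up~\ref{setup}, suppose that $s_0$ is not standard and that $A_{s_0}$ has no CM isogeny factor. Then $h\le cd^c$.
\end{theorem}

We use the notation of section~\ref{sec:stabilisers} for the point $s_0$.

\begin{lemma}\label{frobenius}
There is a finite set of primes $\mathcal P$, independent of $s$, with the following property. Let $v$ be a close place above $p\notin\mathcal P$, and let $\sigma$ be an arithmetic Frobenius at $v$. Suppose that $(s,\sigma s)$ lies on a linking curve. Then the reduction $\bar A$ of $A_{s_0}$ at $v$ has an endomorphism $F$ such that, for every prime $\ell\notin\mathcal P\cup\{p\}$:
\begin{enumerate}[(i)]
\item $v$ is $\ell$-close, and $\gamma_v$ lifts to an element $\hat\gamma_v\in G(\bZ_\ell)$;
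\item $F$ acts invertibly on $T_\ell\bar A=T_\ell A_{s_0}$, is Frobenius-like, and normalises $\Ad(\hat\gamma_v)\fn_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each of the finitely many linking curves $D$, fix a smooth finite cover $D'$ and a product of isogenies $\iota\colon A^\tau\to A$ over $D'$. Choose $\mathcal P$ so that the families, the finite \'etale map $x$, the section $s_0$, the finite maps $D'\to C\times C^\tau$ and the $\iota$ all extend away from $\mathcal P$. Arrange also that the fibre of $D'$ over $(s_0,\tau s_0)$ is flat there. Include in $\mathcal P$ the primes which ramify in $E$, divide the degree of some $\iota$, or are not allowed levels.

Then $s$ and $s_0$ have the same reduction at $v$, and $A[\ell^k]$ splits over the residue disc of $x=0$ for every $k$. Specialisation gives $\hat\gamma_v\colon T_\ell A_s\to T_\ell\bar A=T_\ell A_{s_0}$, which proves (i).

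Choose $t\in D'$ above $(s,\sigma s)$. By finiteness and flatness, it has the same reduction as some $t_0\in D'$ above $(s_0,\sigma s_0)$. So $\iota_t$ and $\iota_{t_0}$ reduce to the same isogeny $\bar\iota\colon\bar A^{(p)}\to\bar A$. Let $F$ be its composite with the relative Frobenius. Then $F$ acts as $\iota_{t_0}\circ\sigma$ on $T_\ell A_{s_0}$, and as $\iota_t\circ\sigma$ on $T_\ell A_s$. Both maps permute the factors by similitudes. They normalise the respective Hodge algebras by (A), and hence also their normalisers.

The multipliers of $F$ are integers divisible exactly once by $p$. They are non-squares in $E$, since $p$ is unramified there. The projector $e_W$ onto a piece lies in $\End(A_{s_0})\otimes E$, so $\tr(e_WF^k)\in E$ for all $k$. Thus $F$ is Frobenius-like.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{height}]
The tangent space to the orbit $G\pi_0$ at $\pi_0$ is isomorphic to $\fn_0^\perp$. Since $\mathcal N$ is reductive, there is an $\mathcal N$-equivariant rational linear projection $\mathrm{pr}$ of $\End(\fg)$ onto this tangent space. The map
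\[ a\colon G\to\fn_0^\perp,\qquad a(\gamma)=\mathrm{pr}(\gamma\pi_s-\pi_0) \]
is dominant, because $\pi_s\in G(\bC)\pi_0$. Let $P$ be as in Proposition~\ref{stabiliser}. We add to the definition of a good prime that $\ell\notin\mathcal P$, and that $P\circ a$ is $\ell$-integral and non-zero on $G$ modulo $\ell$.

If some $H_i$ is a unitary piece for $\fn_0$, fix such an $i$. Then $g_i\ge2$. The centres of the projections of $\fn_0$ and $\fn_s$ to $\fg_i$ are rational lines. Let $J_0$ and $J_s$ be primitive integer generators. Their squares are non-zero integers, of absolute value at most $c(dh)^c$ by Proposition~\ref{complexity}. We also require good primes to exceed $2g_i+1$ and not to divide these integers. There are still at most $c\Lambda$ primes which are not good.

Choose distinct good primes $\ell_+,\ell_-\le c\Lambda^c$ and put $q=\ell_+\ell_-$. If $i$ has been fixed, choose $\gamma\in G(\bZ/q\bZ)$ whose $i$-th component modulo $\ell_\varepsilon$ is given by Lemma~\ref{finitefield} for $J_0$, $J_s$ and $\varepsilon$, for both signs $\varepsilon$. Otherwise choose any $\gamma$. Let $\Omega$ be the set of $q$-close places with $\gamma_v=\gamma$. By Proposition~\ref{equidistribution},
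\[ \mu(\Omega)\ge h/(2m_q)-c\Lambda^c. \]

Let $\ell$ be another good prime, and remove from $\Omega$ the following places.
\begin{enumerate}[(a)]
\item Those which are not $\ell$-close, or for which $P(a(\gamma_v))=0$ at level $\ell$.
\item Those which are archimedean or lie above $\mathcal P\cup\{\ell_+,\ell_-,\ell\}$. They lie above at most $cd$ places of $L$.
\item Those in some $\Omega_\tau$ for which $(s,\tau s)$ lies on no linking curve. There are at most $d$ such sets.
\end{enumerate}
By Proposition~\ref{equidistribution}, Corollary~\ref{oneplace} and Proposition~\ref{conjugates} respectively, the mass removed is at most $cdh\ell^{-1/2}+c(\ell\Lambda)^c$. We can choose $\ell\le c\Lambda^c$ so that the first term is at most $h/(4m_q)$. Then either $h\le c\Lambda^c$, which implies $h\le cd^c$, or some place $v$ remains.

Suppose that $v$ remains, and let $\sigma$ be a Frobenius at $v$. Then $v\in\Omega_\sigma$, so $(s,\sigma s)$ lies on a linking curve and Lemma~\ref{frobenius} provides $F$. On the $\ell$-adic Tate module, $F$ fixes $\pi_0$ and $\hat\gamma_v\pi_s$. It therefore fixes $a(\hat\gamma_v)$, at which $P$ does not vanish. By Proposition~\ref{stabiliser}, the index $i$ exists, $F$ preserves $H_i$, and its trace there is zero. Also $FJ_0=\varepsilon J_0F$ on $H_i$ for some sign $\varepsilon$.

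These are statements about endomorphisms of $\bar A$, so they hold on the $\ell_\varepsilon$-adic Tate module as well. There $F$ also commutes up to sign with $\hat\gamma_vJ_s\hat\gamma_v^{-1}$. Reducing modulo $\ell_\varepsilon$ contradicts the choice of $\gamma$.
\end{proof}

The last step fails for standard points. For a Hecke correspondence, the common stabiliser of two diagonals in general position contains a maximal torus of $\GSp_{2g}$. Such a torus can contain an ordinary Frobenius, so we cannot exclude that all the mass lies at primes of degree one.

\section{Unconditional Zilber--Pink}\label{sec:end}

\subsection{Curves over the algebraic numbers}

\begin{proof}[Proof of Theorem~\ref{main} when $V$ is defined over $\Qb$]
Points of $V$ on proper special subvarieties are algebraic. By Theorem~\ref{conditional} and Proposition~\ref{rigid}, it suffices to prove $h\le cd^c$ for non-standard points $s\in C(\Qb)$ which are not rigid.

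For such $s$, we claim that $\fg_j\subset\fh_s$ whenever $A_j$ is constant. Since $V$ is Hodge generic, $\fh_s$ surjects onto the sum of these $\fg_j$. So it has a simple ideal mapping isomorphically onto $\fg_j$ and acting trivially on the other constant factors. Suppose that this ideal acts non-trivially on $H_i$, with $A_i$ not constant. An isotypic component of $H_i$ is then a tensor product $U_1\otimes U_2$ of rational Hodge structures, with $U_1$ a non-trivial irreducible representation of $\fg_j$. There are only two Hodge types in $H_i$, so $U_1\cong H_j$ and $U_2$ has type $(0,0)$. This makes $s$ rigid, and proves the claim.

Let $I=\{i:\fg_i\not\subset\fh_s\}$. The projection $s_I$ of $s$ to $S_I=\prod_{i\in I}\cA_{g_i}$ is non-standard and has no CM factor. In particular $\dim S_I\ge2$. Its normaliser algebra contains no $\fg_i$, because an ideal acting non-trivially on $H_i$ would then contain $\fg_i$. Divide the points into finitely many classes, according to $I$ and the conjugacy class of this normaliser. In each non-empty class choose a centre $s_0$, and apply Theorem~\ref{height} to $\prod_{i\in I}A_i$. This bounds $h$ for all but finitely many points of the class, which suffices.
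\end{proof}

\subsection{Transcendental field of definition}

The defect of a subvariety is its codimension in its special closure. A subvariety of $Y\subset S$ is optimal if all larger irreducible subvarieties of $Y$ have larger defect. By \cite[Corollary~4.5, Proposition~6.3]{DR18} and \cite{MPT19}, the weakly special closures of the optimal subvarieties of $Y$ are fibres of finitely many product decompositions of finitely many special subvarieties.

\begin{proof}[Proof of Theorem~\ref{main} in general]
We use induction on the transcendence degree of an algebraically closed field of definition $k'$ of $V$. Choose an algebraically closed subfield $k$ over which $k'$ has transcendence degree one. We may assume that $V$ is not defined over $k$. Then $V$ has finitely many $k$-points, and the smallest $k$-subvariety $Y$ containing it is a Hodge generic surface.

Let $s\in V$ be non-standard, of codimension at least $2$ and not defined over $k$. Its $k$-closure is a curve $Y_s\subset Y$ with the same special closure as $s$. The defect of $Y_s$ is at most $\dim S-3$, so $Y_s$ is optimal. The proper special subvarieties in the finite list above contain finitely many points of $V$. For all other $s$, the weakly special closure of $Y_s$ is a fibre of a projection $S\to S_I$. Hence $s_I$ is defined over $k$, and $\fh_s$ contains $\fg_i$ for $i\notin I$. So $s_I$ is non-standard and has codimension at least $2$ in $S_I$.

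The closure $V_I$ of the image of $V$ is Hodge generic in $S_I$ and contains $s_I$, so it is a curve. If $V_I$ is not defined over $k$, it has finitely many $k$-points. If it is, the induction hypothesis applies. Either way there are finitely many $s_I$, and so finitely many $s$.
\end{proof}

\subsection{Hecke translates and isogenies}

\begin{proof}[Proof of Corollary~\ref{cor-translates}]
We check that if $Z$ contains a standard point $s$, then its Hodge generic points $t$ are standard. We may assume that $\fh_s\subset\fh_t$. The spaces $\Hom(W,W')$ attached to the edges in $H_i$ are pairwise non-isomorphic irreducible $\fh_s$-modules. So the projection of $\fh_t$ to $\fg_i$ is obtained from that of $\fh_s$ by merging pieces. Pieces can be linked for $\fh_t$ only if they are linked for $\fh_s$. Merging pieces and removing links preserves the list (0)--(4), so $t$ is standard. Hecke translation conjugates the generic Hodge algebra, and the first two assertions follow from Theorem~\ref{main}.

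For the last assertion, each standard block has dimension at least its codimension. Write $k,k'$ for half the dimensions of the summands which are not required to be planes. In types (1), (2) and (4) the inequalities are
\[ \tbinom{k+1}2+\tbinom{k'+1}2\ge kk',\qquad 2+\tbinom{k+1}2\ge1+2k,\qquad 1+\tbinom{k+1}2+\tbinom{k'+1}2\ge1+k+k'. \]
In type (3) there is equality. Finally, if $\dim S\ge2$ and $\dim Z<\frac12\dim S$, then $Z$ has codimension at least $2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-isogenies}]
Let $B$ be the common factor. An element of $\fh_s$ which acts trivially on $H_n$ acts trivially on every copy of $H_1(B,\bQ)$. So $\fh_s$ meets $\bigoplus_{i<n}\fsp(H_1(B,\bQ))\subset\bigoplus_{i<n}\fg_i$ trivially, and the points in (i) and (ii) have codimension at least $2$. Those in (ii) are never standard. Those in (i) are standard only if they have type (3). Theorem~\ref{main} gives (i) and (ii).

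By (i), all but finitely many of the points in (iii) satisfy $\End A_{s_1}\cong\bZ$. On an asymmetric Hodge generic curve over $\Qb$ there are finitely many isogenous pairs with this property, by \cite[Theorem~1.3]{Orr21}.
\end{proof}

\end{document}
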